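\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ncl}[1]{\langle\langle #1 \rangle\rangle}

\begin{document}

\title{Dimensions of one-cusped arithmetic hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an arithmetic hyperbolic $n$-orbifold can have exactly one cusp if and only if $n\le 11$. This decides the dimensions $12$ through $29$ left open by Stover. We also construct infinitely many orientable one-cusped arithmetic hyperbolic manifolds in each dimension from $3$ to $10$. For manifolds, the only case left undecided is a single commensurability class in dimension $11$.
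\end{abstract}

\maketitle

\section{Introduction}

The modular orbifold and the figure 8 knot complement are both arithmetic, and each has one cusp. In dimension $4$, one-cusped arithmetic manifolds were first built by Kolpakov and Martelli \cite{KM}, and further examples appear in \cite{KS,RT}. If torsion is allowed, reflection groups give examples up to dimension $9$, and Stover \cite{Stover} found examples in dimensions $10$ and $11$.

Having one cusp is nevertheless a severe restriction on an arithmetic group. Chinburg, Long and Reid \cite{CLR} showed that it occurs in only finitely many commensurability classes of dimension $3$. Stover extended this finiteness to all dimensions and proved that there are no examples when $n\ge 30$. This leaves the range $12\le n\le 29$, which our main theorem settles.

\begin{thm}\label{thm:orbifolds}
Let $n\ge2$. There is a one-cusped arithmetic hyperbolic $n$-orbifold if and only if $n\le 11$.
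\end{thm}

Long and Reid \cite{LR} raised the problem of finding one-cusped hyperbolic \emph{manifolds} in higher dimensions. We know of no published arithmetic example above dimension $4$. The usual way of removing torsion, by passing to a principal congruence cover, creates many cusps. Our second theorem shows that they can be joined together again without leaving the commensurability class.

\begin{thm}\label{thm:manifolds}
For each $n$ with $3\le n\le 10$, there are infinitely many orientable one-cusped arithmetic hyperbolic $n$-manifolds.
\end{thm}

One step has a parallel in Hoffman's study of the orbifolds covered by knot complements \cite{Hoffman}. There the presence of a single cusp is played against homomorphisms to $\Z/2\Z$ that kill the parabolic elements. Similarly, for Theorem~\ref{thm:orbifolds}, a homomorphism to a sum of copies of $\Z/2\Z$ kills every peripheral subgroup. We show that the elements outside its kernel are of no help in identifying a certain family of cusps, which gives the following bound.

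\begin{thm}\label{thm:classnumber}
Let $n\ge6$ and let $\Hn/\Gamma$ be a non-compact arithmetic orbifold, defined by the rational quadratic space $V$. There is a positive definite lattice $\Lambda$ of rank $n-1$ such that $V$ is the orthogonal sum of $\Lambda\otimes\Q$ and a hyperbolic plane, and the number of cusps of $\Hn/\Gamma$ is at least the class number of $\Lambda$.
\end{thm}

The link between cusps and class numbers is classical for the isometry group of a lattice. The point here is that it holds without loss for every group in the commensurability class, so that a theorem of Watson \cite{Watson} applies.

For Theorem~\ref{thm:manifolds}, we follow Kolpakov and Martelli in gluing blocks with totally geodesic boundary so that their cusps close up into one cycle. Their block is made of ideal $24$-cells, which are special to dimension $4$. We obtain our blocks by killing parabolic elements and applying Wise's theorems to the quotient.

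The construction needs an embedded totally geodesic hypersurface that enters the cusp, and it does not reach dimension $11$. We leave the following open. By Remark~\ref{rem:eleven}, it concerns one commensurability class.

\begin{question}
Is there a one-cusped arithmetic hyperbolic $11$-manifold?
\end{question}

The two theorems combine as follows, with the modular torus covering the case $n=2$.

\begin{cor}
Let $n\ge 2$ and $n\ne 11$. There is a one-cusped arithmetic hyperbolic $n$-manifold if and only if $n\le 10$.
\end{cor}

\section{Background and the dimension bound}

Our reference for quadratic forms is \cite{OMeara}. We write $x\cdot y$ for the bilinear form and $L^*$ for the dual of a lattice $L$. The lattice is \emph{integral} if $L\subset L^*$, and \emph{square-free} if in addition $L^*/L$ has square-free exponent. Its \emph{class number} is the number of isometry classes in its genus.

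\begin{thm}[Watson \cite{Watson}]\label{thm:watson}
A positive definite lattice of rank at least $11$ has class number at least $2$.
\end{thm}

\subsection{The structure of the group}

Let $V$ be a rational quadratic space of signature $(n,1)$ with $n\ge6$, and let $GO(V)$ be its group of similitudes. Each $g\in GO(V)$ multiplies the form by a positive rational number $\nu(g)$. Every non-uniform arithmetic lattice $\Gamma$ in $\mathrm{Isom}(\Hn)$ is conjugate, for some $V$, to a subgroup of $GO(V)/\Q^\times$ commensurable with the image of the isometry group of a lattice in $V$ (see \cite{LM,Borel}). The cusps of $\Hn/\Gamma$ correspond to the $\Gamma$-orbits of isotropic lines in $V$.

The multiplier induces a homomorphism
$$\nu\colon\Gamma\to \Q_{>0}/(\Q^\times)^2\cong\bigoplus_p\Z/2\Z$$
with finite image. Let $\Gamma_0$ be its kernel. Each element of $\Gamma_0$ is represented by an isometry of $V$, unique up to sign. For a lattice $L\subset V$ and an isotropic line $\ell$, put
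$$\Lambda(\ell)=(L\cap\ell^\perp)/(L\cap\ell).$$
This is a positive definite lattice of rank $n-1$.

\begin{lem}\label{lem:squarefree}
The group $\Gamma_0$ preserves a square-free lattice $L$. For such an $L$, the genus of each $\Lambda(\ell)$ is a single spinor genus.
\end{lem}

\begin{proof}
A lattice has finitely many $\Gamma_0$-translates, and a multiple of their sum is invariant and integral. Choose $L$ maximal among invariant integral lattices. For each prime $p$, the lattice $L+(pL^*\cap p^{-1}L)$ is again invariant and integral. If $z\in L^*$ had order $p^2$ in $L^*/L$, this lattice would contain $pz\notin L$. Hence $L$ is square-free.

The dual of $\Lambda(\ell)$ is the image of $L^*\cap\ell^\perp$ in $\ell^\perp/\ell$, so $\Lambda(\ell)$ is square-free too. At every prime it therefore has at most two Jordan components, and one of them has rank at least $3$. Its local spinor norm groups then contain all units, and the conclusion follows from \cite[92:5, 93:20 and 102:9]{OMeara}.
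\end{proof}

\subsection{A homomorphism that kills the peripheral subgroups}

Fix $L$ as in Lemma~\ref{lem:squarefree}. Let $\gamma_1=1,\gamma_2,\dots,\gamma_s\in GO(V)$ represent the cosets of $\Gamma_0$ in $\Gamma$. Let $|\cdot|_p$ denote both the $p$-adic absolute value and the norm on $V\otimes\Q_p$ with values in $p^\Z\cup\{0\}$ and unit ball $L\otimes\Z_p$. Define
$$\|x\|_p=\max_i\ |\nu(\gamma_i)|_p^{-1/2}\,|\gamma_i x|_p .$$
For $x\neq 0$ this is an integral power of $p^{1/2}$. The parity of the exponent depends only on the line $\ell$ spanned by $x$, and we call it $\delta_p(\ell)\in\Z/2\Z$. Write $\delta(\ell)=(\delta_p(\ell))_p$.

\begin{lem}\label{lem:delta}
For every $\gamma\in\Gamma$ we have $\delta(\gamma\ell)=\delta(\ell)+\nu(\gamma)$. In particular, $\nu$ kills every peripheral subgroup, and two $\Gamma$-equivalent lines with the same value of $\delta$ are $\Gamma_0$-equivalent.
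\end{lem}

\begin{proof}
The $i$th term in the definition of $\|x\|_p$ is unchanged if $\gamma_i$ is multiplied by a rational scalar, or on the left by an isometry of $L$. So it depends only on the coset of $\gamma_i$. Right multiplication by $\gamma$ permutes the cosets. For any representative $g\in GO(V)$ of $\gamma$, this gives $\|gx\|_p=|\nu(g)|_p^{1/2}\|x\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classnumber}]
Choose a hyperbolic plane in $V$ and an isotropic line $\ell$ in it. Identify the orthogonal complement $A$ of the plane with $\ell^\perp/\ell$, and put $\Lambda=\Lambda(\ell)$. Let $\mathbb{A}_f$ denote the finite adeles. By Lemma~\ref{lem:squarefree}, every class in the genus of $\Lambda$ contains a lattice $h^{-1}\Lambda$ with $h\in\Spin(A)(\mathbb{A}_f)$. Regard $h$ as an element of $\Spin(V)(\mathbb{A}_f)$ acting trivially on the hyperbolic plane.

Let $U$ be the open subgroup of $\Spin(V)(\mathbb{A}_f)$ preserving each lattice $\gamma_i^{-1}L$. It preserves $L$ and all the functions $\|\cdot\|_p$. Since $V$ is indefinite, strong approximation \cite[Theorem 7.12]{PR} gives $g\in\Spin(V)(\Q)$ of the form $g=uh$ with $u\in U$.

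As $h$ fixes $\ell$, we have $g\ell=u_p\ell$ over each $\Q_p$, and so $\delta(g\ell)=\delta(\ell)$. Also $g^{-1}L=h^{-1}L$, so $g^{-1}$ induces an isometry from $\Lambda(g\ell)$ to $h^{-1}\Lambda$. Thus every class in the genus occurs as $\Lambda(\ell')$ for a line $\ell'$ with $\delta(\ell')=\delta(\ell)$. If two such lines define the same cusp, they are $\Gamma_0$-equivalent by Lemma~\ref{lem:delta}, and their lattices are isometric. Distinct classes therefore give distinct cusps.
\end{proof}

\subsection{Realization by orbifolds}\label{sub:lattices}

The existence half of Theorem~\ref{thm:orbifolds} is known \cite{Stover}. We give a short proof because we need these particular examples later. The argument is the familiar reduction by covering radius (compare \cite[Chapter 27]{CS}).

Let $\Lambda$ be a positive definite even lattice of rank $n-1$. Set $L=\Z e\oplus\Z f\oplus\Lambda$, where $e$ and $f$ are isotropic, orthogonal to $\Lambda$, and satisfy $e\cdot f=-1$. Let $S$ be the isometry that exchanges $e$ and $f$ and fixes $\Lambda$. For $y\in\Lambda$ define an isometry of $L$ by
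$$T_y(ae+bf+x)=\bigl(a+x\cdot y+\tfrac12 b\,y\cdot y\bigr)e+bf+(x+by).$$
Write $\rho(\Lambda)$ for the square of the covering radius of $\Lambda$.

\begin{lem}\label{lem:euclid}
If $\rho(\Lambda)<2$, the group generated by $S$ and the $T_y$ is transitive on the isotropic lines of $L\otimes\Q$.
\end{lem}

\begin{proof}
An isotropic line is spanned by a vector $ae+bf+x\in L$ with $a,b\ge0$ and $x\cdot x=2ab$. If $b=0$, the line is $\Q e$. Otherwise, after applying some $T_y$, we have $x\cdot x<2b^2$ and hence $a<b$. Applying $S$ now decreases $b$, and we finish by induction.
\end{proof}

The function $\rho$ is additive over orthogonal sums. For root lattices it takes the following values \cite[Chapter 4]{CS}.
$$
\begin{array}{c|cccccccc}
 & A_1&A_2&A_3&D_4&D_5&E_6&E_7&E_8\\ \hline
\rho & 1/2&2/3&1&1&5/4&4/3&3/2&1
\end{array}
$$
For $3\le n\le10$, let $\Lambda'$ be the lattice of rank $n-2$ in this table. We choose $\Lambda$ and a vector $w\in\Lambda^*$ as follows.

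{\bf Case 1:} If $n\neq9$, let $\Lambda=\Lambda'\oplus A_1$ and let $w$ be half a root of the last summand. Then $w\cdot w=1/2$ and $\rho(\Lambda)\le 11/6$.

{\bf Case 2:} If $n=9$, take $t$ orthogonal to $\Lambda'=E_7$ with $t\cdot t=10$, and take $g\in E_7^*$ with $g\cdot g=3/2$. Let $\Lambda$ be the even lattice generated by $E_7$, $t$ and $g+t/2$, and let $w=t/5$. Then $w\cdot w=2/5$.

This lattice consists of layers at spacing $\sqrt{5/2}$, which project alternately to $E_7$ and $g+E_7$. A point at distance less than $\sqrt{1/2}$ from the hyperplane of a layer has squared distance less than $1/2+3/2$ from $\Lambda$. Any other point is within $\sqrt{5/2}-\sqrt{1/2}<1$ of two consecutive such hyperplanes. Those two layers together project onto $E_7^*$, which is an orthogonal projection of $E_8$ and so has $\rho\le1$. Hence $\rho(\Lambda)<2$.

In both cases $\Lambda\cap w^\perp=\Lambda'$, and the reflection $R$ in $w^\perp$ preserves $\Lambda$.

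\begin{proof}[Proof of Theorem~\ref{thm:orbifolds}]
For $n\ge12$, Theorems~\ref{thm:classnumber} and~\ref{thm:watson} show that every non-compact arithmetic orbifold has at least two cusps. For $n\le11$, apply Lemma~\ref{lem:euclid} to the lattices above, to $A_1$ when $n=2$, and to $E_8\oplus A_2$ when $n=11$. In each case the quotient of $\Hn$ by the isometry group of $L$ has one cusp.
\end{proof}

\begin{rem}\label{rem:eleven}
Up to similarity, the only positive definite lattices of rank $10$ and class number one are $E_8\oplus A_2$ and its dual \cite{LK}. By Theorem~\ref{thm:classnumber}, all one-cusped arithmetic $11$-orbifolds are therefore commensurable.
\end{rem}

\section{One-cusped manifolds}

Fix $3\le n\le10$, and let $L$, $w$ and $R$ be as in \S\ref{sub:lattices}. Let $\widehat\Gamma$ be the group of isometries of $L$ that preserve each half of the light cone and send $w$ into $\pm w+L$. It is an arithmetic lattice containing $S$, $R$ and all the $T_y$. From now on, $\Gamma$ is its orientation-preserving subgroup.

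Let $H\subset\Hn$ be the hyperplane orthogonal to $w$, cooriented by $w$. Let $\Gamma_H$ and $\Gamma_w$ be the stabilizers of $H$ and $w$ in $\Gamma$. The quotient $H/\Gamma_w$ has finite volume, and the translates of $H$ form a locally finite family.

\begin{lem}\label{lem:walls}
The group $\Gamma$ is transitive on its parabolic fixed points, and $\Gamma_w$ is transitive on those in $\partial H$. Some $\iota\in\Gamma_H$ exchanges the sides of $H$. Distinct translates of $H$ are disjoint.
\end{lem}

\begin{proof}
Lemma~\ref{lem:euclid}, applied to $\Lambda$ and to $\Lambda'$, gives the transitivity statements in $\widehat\Gamma$. The reflection in a root of $\Lambda'$ fixes $e$ and $w$, so it can be used to correct orientations. Its product with $R$ serves as $\iota$.

If $w_1,w_2\in\Gamma w$, then $w_1\cdot w_2\in\pm w\cdot w+\Z$. Since $w\cdot w\le1/2$, this forces $|w_1\cdot w_2|\ge w\cdot w$. So the corresponding hyperplanes do not cross.
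\end{proof}

Let $\Gamma(3)$ be the subgroup of $\Gamma$ acting trivially on $L^*/3L$. By Minkowski's lemma, it is torsion-free and its peripheral subgroups consist of translations. We fix a $\Gamma$-invariant family of disjoint horoballs, each meeting only those translates of $H$ that pass through its center. These give the cusp neighborhoods in all covers of $\Hn/\Gamma$.

We will cut finite covers along translates of $H$ and reglue finitely many pieces by isometries that lie locally in $\Gamma$. Such gluings respect the horoballs. The result is therefore complete and of finite volume, and it is again a finite cover of $\Hn/\Gamma$.

\subsection{Coherent systems of walls}

A \emph{wall} of a finite manifold cover $M$ is the image of a translate of $H$. The walls entering a given cusp are parallel there. We call a collection of cooriented walls a \emph{coherent system} if every cusp cross-section fibers over an oriented circle in such a way that
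\begin{enumerate}
\item the system meets the cross-section in a non-empty set of fibers, all cooriented in the direction of the circle, and
\item consecutive fibers in this set belong to different walls.
\end{enumerate}
A coherent system cuts the cusp neighborhoods into \emph{slabs}. Each slab runs from the positive side of one wall to the negative side of another. The preimage of a coherent system in a finite cover is coherent.

\begin{lem}\label{lem:coherent}
Some finite manifold cover of $\Hn/\Gamma$ has a coherent system.
\end{lem}

\begin{proof}
Cut $\Hn/\Gamma(3)$ along all its walls. Let $X$ be one of the pieces, and number its boundary components $1,\dots,r$. Each cusp of $X$ has cross-section $T^{n-2}\times[0,1]$. In a lift of this cusp, the outward normals $w_1,w_2\in\Gamma w$ of the two sides satisfy $w_1\cdot w_2=-w\cdot w$. If the sides belonged to the same boundary component, then $w_2\in\Gamma(3)w_1$, and $w_1\cdot w_2\in w\cdot w+3\Z$. This is impossible, so each cusp joins two different boundary components.

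Let $p$ be a large prime, let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $\F_p^r$, and let $Z_k$ be the set of vectors with coordinate sum $k$. Take a copy $X_z$ of $X$ for each $z\in Z_0$ and a mirror copy $\overline X_z$ for each $z\in Z_1$. Glue the $i$th boundary component of $X_z$ to that of $\overline X_{z+\varepsilon_i}$ by the identity. Call the resulting wall $(i,z)$ and coorient it away from $X_z$. The product of the reflections in any two translates of $H$ lies in $\Gamma$, so this manifold is a finite cover of $\Hn/\Gamma$.

A cusp of this cover is given by a cusp of $X$, joining $i$ and $j$ say, together with an affine line $\lambda\subset Z_0$ in the direction $\varepsilon_i-\varepsilon_j$. It crosses each of the walls $(i,z)$ and $(j,z)$ with $z\in\lambda$ exactly once. The walls $(i,z)$ are crossed in one direction and the walls $(j,z)$ in the other.

For every pair $\{i,j\}$ and every line in the direction $\varepsilon_i-\varepsilon_j$, label the line $i$ or $j$ by an independent toss of a fair coin. Keep the wall $(i,z)$ if all $r-1$ lines through $z$ in the directions $\varepsilon_i-\varepsilon_k$, $k\ne i$, are labeled $i$.

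Suppose a line $\lambda$ in the direction $\varepsilon_i-\varepsilon_j$ is labeled $i$. Then no wall $(j,z)$ with $z\in\lambda$ is kept. The $p$ walls $(i,z)$ with $z\in\lambda$ depend on disjoint sets of the remaining coins, so they are kept independently, each with probability $2^{2-r}$. The probability that fewer than two are kept decays exponentially in $p$, while the number of lines is polynomial in $p$. For large $p$, some labeling therefore keeps at least two walls for every line. The kept walls form a coherent system.
\end{proof}

\subsection{Killing parabolic elements}

In order to reglue freely, we want all the walls to be isometric and symmetric. We also want two of them to share only one slab. We arrange this in a quotient by parabolic elements, using three known results. Throughout, ``virtually special'' means virtually compact special.

\begin{thm}[Wise]\label{thm:fill}
Let $\Delta$ be a torsion-free non-uniform arithmetic lattice with abelian cusp subgroups $P_1,\dots,P_c$. There are finite index subgroups $P_i^\circ\le P_i$ such that, if $N_i\le P_i^\circ$ and each $P_i/N_i$ is virtually cyclic, then $\Delta/\ncl{N_1,\dots,N_c}$ is hyperbolic and virtually special.
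\end{thm}

This is \cite[Theorem 15.6]{Wise}. It applies because $\Delta$ is the fundamental group of a cube complex that has a finite special cover \cite{BHW} and is sparse \cite{HrW}.

\begin{thm}[Fujiwara and Manning \cite{FM}]\label{thm:FM}
Let $M$ be a finite volume hyperbolic manifold with disjoint torus cusp neighborhoods. Fiber each boundary torus over a circle by parallel geodesic tori whose closed geodesics are all longer than $2\pi$. Remove the cusp neighborhoods and cone off each fiber. The resulting compact space $\widehat M$ has a locally $\mathrm{CAT}(\kappa)$ metric for some $\kappa<0$.
\end{thm}

The cone points of each cusp form a \emph{core circle}. The metric constructed in \cite{FM} is the hyperbolic one outside the filled regions. Inside them it is a warped product, locally of the form $dt^2+f_1(t)^2dx^2+f_2(t)^2|dy|^2$, where $y$ runs along the fibers and $x$ is perpendicular to them.

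The third result is Wise's malnormal special quotient theorem, in the form given in \cite{AGM}, combined with the Dehn filling theorem of \cite{Osin}.

\begin{thm}\label{thm:MSQT}
Let $G$ be hyperbolic and virtually special, and let $B_1,\dots,B_m$ be a malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot B_i\triangleleft B_i$ with the following property. Suppose each $N_i\triangleleft B_i$ lies in $\dot B_i$ and is either trivial or of finite index. Then $G/\ncl{N_1,\dots,N_m}$ is hyperbolic and virtually special, and each $B_i/N_i$ embeds in it as a quasiconvex subgroup.
\end{thm}

We also use that in a hyperbolic virtually special group, quasiconvex subgroups are separable \cite{HW}, and so are products of two quasiconvex subgroups \cite{Minasyan}.

\begin{prop}\label{prop:block}
There is a finite manifold cover $M$ of $\Hn/\Gamma$ with a coherent system, and a finite index subgroup $\Theta\le\Gamma_w$ that is normal in $\Gamma_H$, such that:
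\begin{enumerate}
\item each wall of the system is identified with $\Sigma=H/\Theta$, respecting coorientations, by an element of $\Gamma$;
\item $\Sigma$ has at least two cusps;
\item there are two distinct walls with exactly one slab running from the first to the second.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a finite index normal subgroup $\Delta$ of $\Gamma$, contained in $\Gamma(3)$ and in the group of the cover from Lemma~\ref{lem:coherent}. By residual finiteness, we may assume that all closed geodesics on its cusp tori are longer than $2\pi$. For a parabolic fixed point $\xi$, let $Q_\xi\cong\Z^{n-2}$ be the group of translations in $\Delta$ that fix $\xi$ and are parallel to the translates of $H$ through $\xi$.

Let $K$ be generated by the $k$th powers of the elements of all the $Q_\xi$. This subgroup is normal in $\Gamma$. By Theorem~\ref{thm:fill}, we can choose $k\ge 1$ so that $\Delta/K$ is hyperbolic and virtually special. Let $G=\Delta_1/K$ be a torsion-free subgroup of finite index. Each $\Delta_1\cap Q_\xi$ has finite image in $G$ and so lies in $K$. Hence these subgroups generate $K$.

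Put $M_1=\Hn/\Delta_1$, and let $\Sigma_1,\dots,\Sigma_m$ be the walls of its coherent system. Apply Theorem~\ref{thm:FM}, with fibers parallel to the walls. Then $\pi_1(\widehat M_1)=G$. Each wall closes up to a compact subspace $\widehat\Sigma_i$, and these subspaces are disjoint. Each slab determines an arc of a core circle, which we call its \emph{core arc}.

\begin{claim}
The groups $\pi_1(\widehat\Sigma_i)$ form a malnormal collection of quasiconvex subgroups of $G$. In the universal cover of $\widehat M_1$, at most one core arc runs from one given lifted wall to another.
\end{claim}

\begin{proof}[Proof of Claim]
Near each of its points, $\widehat\Sigma_i$ is the fixed set of a local isometry. In a filled region this isometry is a reflection in the coordinate $x$. So the lifted walls are disjoint convex sets, and their stabilizers act on them cocompactly. A non-trivial element preserving two of them would have its unique axis in both. This proves the first statement.

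A core circle is the fixed set of the translations along the fibers, so it is a local geodesic. It is reversed by the local reflection in any wall that it crosses. It therefore makes an angle of at least $\pi/2$ with every direction in that wall. Two core arcs between the same lifted walls would give a quadrilateral with all angles at least $\pi/2$, which cannot exist in a $\mathrm{CAT}(\kappa)$ space with $\kappa<0$.
\end{proof}

Number the walls so that some slab $\sigma$ runs from $\Sigma_1$ to $\Sigma_2$. Choose lifts $Y_i$ of the $\widehat\Sigma_i$ so that a lift of the core arc of $\sigma$ runs from $Y_1$ to $Y_2$. Let $B_i$ be the stabilizer of $Y_i$, and take $\dot B_i$ from Theorem~\ref{thm:MSQT}. There are elements $\gamma_i\in\Gamma$ such that $\gamma_iH$ is a cooriented lift of $\Sigma_i$ and $B_i$ is the image of $\Delta_1\cap\gamma_i\Gamma_w\gamma_i^{-1}$. We now define four homomorphisms from $G$ to finite groups.

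First, for each slab $\tau\ne\sigma$ from $\Sigma_1$ to $\Sigma_2$, lift its core arc to one running from $Y_1$ to some $g_\tau Y_2$. By the claim, $g_\tau\notin B_1B_2$. Choose a finite quotient $\chi$ with
\begin{equation}\label{eq:chi}
\chi(g_\tau)\notin\chi(B_1)\chi(B_2)\quad\text{for all such }\tau.
\end{equation}

Second, consider $G/\ncl{\dot B_2}$. The torsion-free group $B_1$ embeds in it as a quasiconvex subgroup, and so meets the finite group $B_2/\dot B_2$ trivially. By separability, there is a finite quotient $\psi$ of $G$ such that
\begin{equation}\label{eq:psi}
b\in B_2\text{ and }\psi(b)\in\psi(B_1)\quad\Longrightarrow\quad b\in\dot B_2 .
\end{equation}

For each $i$, the preimage of $\dot B_i\cap\ker\chi\cap\ker\psi$ in $\Delta_1\cap\gamma_i\Gamma_w\gamma_i^{-1}$ is conjugated by $\gamma_i^{-1}$ to a finite index subgroup of $\Gamma_w$. Let $\Theta$ be the intersection of all $\Gamma_H$-conjugates of these $m$ subgroups. Since $K$ is normal in $\Gamma$, we have $K\cap\Gamma_w\le\Theta$. Let $N_i\triangleleft B_i$ be the image of $\gamma_i\Theta\gamma_i^{-1}$.

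Theorem~\ref{thm:MSQT} and residual finiteness give the last two quotients. The quotient $\theta$ has $\ker\theta\cap B_i=N_i$ for all $i$. The quotient $\theta'$ has $\ker\theta'\cap B_2=\dot B_2$ and $\ker\theta'\cap B_i=N_i$ for $i\ne2$.

Put $\Phi=(\chi,\psi,\theta,\theta')$, and let $M$ be the cover of $M_1$ determined by $\ker\Phi$. We have $\ker\Phi\cap B_i=N_i$, and the preimage of $N_i$ in $\pi_1(\Sigma_i)$ is $\gamma_i\Theta\gamma_i^{-1}$. This proves (1). Since $\Theta\le\Gamma(3)$, the vectors $e$ and $f$ give different cusps of $\Sigma$, which proves (2).

Suppose $\Phi(b_1)=\Phi(b_2)$ with $b_i\in B_i$. Then $b_2\in\dot B_2$ by \eqref{eq:psi}. Hence $\theta'(b_1)=1$, so $b_1\in N_1$. This shows that $\Phi(B_1)\cap\Phi(B_2)$ is trivial.

Finally, consider a slab of $M$ from the wall determined by $Y_1$ to the wall determined by $Y_2$. It covers a slab $\tau$ of $M_1$. A lift of its core arc is the translate, by some $b\in B_1$, of the chosen lift for $\tau$. Setting $g_\sigma=1$, we then have $\Phi(bg_\tau)\in\Phi(B_2)$. By \eqref{eq:chi}, $\tau=\sigma$. It follows that $\Phi(b)\in\Phi(B_1)\cap\Phi(B_2)$, so $\Phi(b)=1$. There is thus exactly one such slab, which proves (3).
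\end{proof}

\subsection{Realization by manifolds}

It remains to solve a problem about permutations.

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
Take $M$ from Proposition~\ref{prop:block}. Number the walls of its system $1,\dots,q$, so that exactly one slab runs from wall $1$ to wall $2$. Let $C$ be the set of cusps of $\Sigma$, let $C_i=\{i\}\times C$, and let $E=C_1\cup\dots\cup C_q$. Following each slab from its start to its end defines a permutation $a$ of $E$.

The finite group $D=\Gamma_w/\Theta$ acts on $\Sigma$ by isometries, and it is transitive on $C$ by Lemma~\ref{lem:walls}. So the wreath product $D\wr \mathrm{Sym}(q)$ acts on the union of the walls and on $E$. Let $\mathcal G$ be the permutation group of $E$ generated by this action and $a$.

\begin{claim}
$\mathcal G$ contains every even permutation of $E$.
\end{claim}

\begin{proof}[Proof of Claim]
The set $a(C_1)\cap C_2$ is a single point $x$. Take any $x_1\in a(C_1)\setminus\{x\}$ and $x_2\in C_2\setminus\{x\}$. Such points exist because $|C|\ge2$. There is an element of $\mathcal G$ supported in $a(C_1)$ that takes $x$ to $x_1$, and one supported in $C_2$ that takes $x$ to $x_2$. Their supports meet only in $x$, so their commutator is a $3$-cycle on $\{x,x_1,x_2\}$.

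Join two points of $E$ when some $3$-cycle in $\mathcal G$ moves both. One component of this graph contains all of $C_2$ and a point outside $C_2$. The graph is invariant under all permutations of the walls, so it is connected. A family of $3$-cycles whose supports connect $E$ generates the alternating group.
\end{proof}

Cut $M$ along the system to obtain a possibly disconnected manifold $W$. Its boundary consists of $q$ \emph{entry} copies of $\Sigma$, where slabs start, and $q$ \emph{exit} copies, where they end. Stack copies of $W$, gluing the exits of each to the entries of the next by elements of $D\wr\mathrm{Sym}(q)$.

Let $E^-$ and $E^+$ be the copies of $E$ indexing the cusps of the entries and exits of the whole stack. Its slabs give a bijection $\pi\colon E^-\to E^+$. Since $a$ has finite order, every element of $\mathcal G$ occurs as $\pi$, and it occurs for arbitrarily tall stacks.

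Close up the stack as follows. Glue entry $1$ to entry $2$, and exit $1$ to exit $2$, by the isometry of $\Sigma$ induced by $\iota$. For $i\ge3$, glue exit $i$ to entry $i$ by the identity. These gluings lie locally in $\Gamma$, so the result is a manifold that finitely covers $\Hn/\Gamma$. They also give a perfect matching $\mu$ of $E^-\sqcup E^+$ that does not depend on the stack. The cusps of the closed-up stack correspond to the cycles of the graph $\mu\cup\pi$.

The matching $\mu$ has $|C|$ pairs of type $(-,-)$ and $|C|$ pairs of type $(+,+)$, and its other pairs are mixed. Arrange the pairs of the first two types alternately around a circle. After one pair of type $(-,-)$, insert all the mixed pairs, each in the order $(+,-)$. Now join the last point of each pair to the first point of the next. This defines a bijection $\pi\colon E^-\to E^+$ for which $\mu\cup\pi$ is a single cycle.

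This cycle traverses some edge of $\pi$ from $u^-$ to $u^+$, and another from $v^+$ to $v^-$. Replace these two edges by $u^-v^+$ and $v^-u^+$. This reverses the segment from $u^+$ to $v^+$, so there is still a single cycle, and it changes $\pi$ by a transposition. We may therefore take $\pi$ to be even, and by the claim it is realized by a stack.

The resulting manifold has exactly one cusp. It is connected, because each component of a finite cover of $\Hn/\Gamma$ has a cusp. It is orientable and arithmetic because it covers $\Hn/\Gamma$. Taller stacks give examples of arbitrarily large volume.
\end{proof}

\end{document}
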